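\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}

\newcommand{\id}{{\rm id}}
\newcommand{\fs}{{\mathfrak S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\oo}{{\circ}}
\newcommand{\xx}{{\bullet}}
\DeclareMathOperator{\poin}{Poin}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Lower Bruhat intervals of permutations need not be unimodal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there are permutations $w$ for which the rank numbers of
the Bruhat interval $[\id,w]$ are not unimodal. These are the even
Betti numbers of a Schubert variety in the complete flag variety.

In fact almost all elements of $[\id,w]$ can be concentrated near two
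widely separated ranks, in any prescribed proportions. It follows that
the Betti numbers can have any number of peaks with arbitrarily deep
valleys between them, and can approximate any histogram in a suitable
range of degrees. The proof is probabilistic. It uses rank conditions
to amplify the move of a single rook until its effect on the length
exceeds all random fluctuations.
\end{abstract}

\maketitle

\section{Introduction}
The Schubert cells of the complete flag variety are indexed by
permutations, and their closure relation is the Bruhat order. The
Schubert variety of $w\in\fs_n$ therefore has the Poincar\'e polynomial
\[
\poin_{[\id,w]}(q)=\sum_{u\le w}q^{\ell(u)}=\sum_{r=0}^{\ell(w)}f^w_r\,q^r,
\]
where $f^w_r$ is its $2r$th Betti number. No usable formula is known in
general, but one can ask about the shape of the sequence.
\begin{enumerate}
\item Does it increase in the beginning?
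\item Does it decrease in the end?
\item Is it unimodal, that is, does it turn only once?
\end{enumerate}
For a smooth Schubert variety the hard Lefschetz theorem gives a
positive answer to all three questions. For arbitrary $w$, Bj\"orner
and Ekedahl~\cite{BE} proved that $f^w_r\le f^w_s$ whenever
$r<s\le\ell(w)-r$, so the first half of the sequence is weakly
increasing. They also proved that the last $k$ terms are weakly
decreasing once $\ell(w)$ is large enough in terms of $k$.

The third question has remained open. Sj\"ostrand~\cite{Sj} expressed
$\poin_{[\id,w]}(q)$ as a $q$-rook number of a skew Ferrers board when
$w$ avoids four patterns, and asked about unimodality for the
polynomials he obtained. Brenti~\cite[Conj.~2.11]{Br} conjectured that
all Bruhat intervals in Weyl groups are even rank log-concave. Burrull,
Gui and Hu~\cite{BGH} proved an asymptotic form of log-concavity for
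affine Grassmannians, and they record the behaviour of the upper half
of the sequence as an open problem. The closest negative result is due
to Stanton~\cite{St} and concerns Grassmannians: the Betti numbers for
the partition $(8,8,4,4)$ contain the consecutive terms $31,30,31$.
This does not settle the case of complete flags, because pulling back
from a Grassmannian multiplies the Poincar\'e polynomial by two
$q$-factorials, which smooth the coefficients.

We answer the third question in the negative, and show that the failure
is not confined to small dips. As in~\cite{Sj} we view a lower interval
as a set of rook configurations, but we need rank conditions that are
more general than staying on a board.

Section~\ref{sec:tables} contains the background on rooks and tables,
and the results are stated in Section~\ref{sec:results}. In
Section~\ref{sec:random} we define a random table, and in
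Section~\ref{sec:amplify} we show that it has the amplifying property
we want. Section~\ref{sec:top} turns the table into a permutation and
Section~\ref{sec:proof} completes the proof. Some open problems are
collected in Section~\ref{sec:open}.

\section{Rook configurations and tables}\label{sec:tables}
Draw $u\in\fs_n$ as $n$ non-taking rooks in the usual matrix
convention. Then $\ell(u)$ counts the pairs of rooks of which one is
north-east of the other. Moreover $u\le w$ if and only if every
rectangle at the south-west corner of the board contains at most as
many rooks of $u$ as of $w$; see~\cite[Th.~2.1.5]{BB}.

A \emph{table} is a matrix $N$ of nonnegative integers, and its
\emph{margins} are its row and column sums. We number the rows
$0,\dots,I+1$ \emph{from the bottom} and the columns $0,\dots,J+1$ from
the left. For a set $Q$ of cells, $N(Q)$ is the sum of the entries in
$Q$. For $0\le i\le I$ and $0\le j\le J$, the north-east corner of the
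cell $(i,j)$ is called the \emph{point} $(i,j)$. It lies on
\emph{line} $i$, the upper edge of row $i$. Put
\[
F_N(i,j)=N([0,i]\times[0,j]),
\]
and write $N\preceq W$ if $N$ and $W$ have the same margins and
$F_N\le F_W$ at all points. If $g$ is a function on the points,
extended by zero, let
\[
\partial g(i,j)=g(i,j)-g(i-1,j)-g(i,j-1)+g(i-1,j-1).
\]
This matrix has zero margins and $F_{\partial g}=g$. Two tables with
the same margins satisfy $N-N'=\partial(F_N-F_{N'})$.

Given margins with total $n$, cut the $n\times n$ board into horizontal
and vertical bands of these widths. Counting the rooks of $u$ in each
block gives a table $N(u)$. This is the classical description of
parabolic double cosets; see Diaconis and Simper~\cite{DS}. The three
lemmas below are standard in substance. For a closer study of
inversions in a double coset, see Paguyo~\cite{Pa}.

\begin{lemma}\label{lm:bruhat}
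For every table $W$ there is a permutation $w$ such that $u\le w$ if
and only if $N(u)\preceq W$. If $u$ is uniform in $[\id,w]$, the
probability of each table $N\preceq W$ is proportional to
$1/\prod_zN(z)!$, the product being over all cells.
\end{lemma}
\begin{proof}
Let $w$ be the permutation with table $W$ whose rooks rise from left to
right within every band. Consider a south-west rectangle that reaches
$r$ rows and $s$ columns into the block $(i,j)$. If $F=F_{N(u)}$, the
rectangle contains at most
\[
\min\{F(i-1,j-1)+r+s,\ F(i,j-1)+s,\ F(i-1,j)+r,\ F(i,j)\}
\]
rooks of $u$, where the boundary values of $F$ are given by the
margins. For $u=w$ equality holds. Hence $N(u)\preceq W$ implies
$u\le w$, and the converse is clear. The number of permutations with
table $N$ is the product of the factorials of the margins divided by
$\prod_zN(z)!$.
\end{proof}

\begin{lemma}\label{lm:length}
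Let $u\in\fs_n$ be uniform among the permutations with table $N$, and
put $\Lambda(N)=\EE\,\ell(u)$. Then $\ell(u)$ has variance at most
$n^3$. If $N$ and $N'$ have the same margins, then
\[
\Lambda(N)-\Lambda(N')=\frac14\sum_p(F_N-F_{N'})(p)\cdot(N+N')(\square_p),
\]
where $\square_p$ is the set of four cells around the point $p$.
\end{lemma}
\begin{proof}
We can generate $u$ by dropping $N(z)$ independent uniform points into
each cell $z$ and recording their relative order. Moving one point
changes the length by less than $n$, so the Efron--Stein
inequality~\cite[Th.~3.1]{BLM} bounds the variance by $n^3$. Summing
over pairs of points gives
$\Lambda(N)=\frac12\binom n2+\frac14\langle N,N\rangle$, where
\[
\langle N,N'\rangle=\sum N(i,j)N'(i',j')\sgn(i-i')\sgn(j-j').
\]
Thus $\Lambda(N)-\Lambda(N')=\frac14\langle\partial(F_N-F_{N'}),N+N'\rangle$.
Now sum by parts in both indices, noting that
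$\sgn(i+1-i')-\sgn(i-i')$ is $1$ for $i'\in\{i,i+1\}$ and $0$
otherwise.
\end{proof}

Let $N$ have independent Poisson entries with means $\lambda(z)$. A
rectangle $Q$ of cells is \emph{$d$-regular} if
$|N(Q')-\lambda(Q')|\le d$ for every rectangle $Q'\subseteq Q$ with the
same south-west corner.

\begin{lemma}\label{lm:poisson}
The probability that $Q$ is not $d$-regular is at most
\[
8\exp\bigl(-d^2/(2\lambda(Q)+d)\bigr).
\]
\end{lemma}
\begin{proof}
Let $Z(i,j)$ be the centred partial sums and $Z$ the centred total. For
real $\vartheta$, the sequence $\max_j\exp(\vartheta Z(i,j)/2)$ is a
submartingale in $i$. Apply Doob's maximal inequality to its square,
and then Doob's $L^2$ inequality along the last row. This gives
\[
\PP\bigl(\max_{i,j}\vartheta Z(i,j)\ge|\vartheta|d\bigr)
\le4\exp(-|\vartheta|d)\,\EE\exp(\vartheta Z).
\]
Optimising for each sign of $\vartheta$ yields the usual Bernstein
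bound for a Poisson variable.
\end{proof}

\section{Results}\label{sec:results}
The main theorem says that every two-point distribution is a limit of
rescaled rank distributions of lower intervals, at every large scale.

\begin{theo}\label{th:main}
For every $\eta>0$ there is a $D_0$ with the following property. For
all real $D\ge D_0$ and all $\theta\in[0,1]$ there are a permutation
$w$ and a number $L$ such that a uniformly random $u\in[\id,w]$
satisfies
\begin{align*}
\PP\bigl(|\ell(u)-L|\le\eta D\bigr)&\ge1-\theta-\eta,\\
\PP\bigl(|\ell(u)-L-D|\le\eta D\bigr)&\ge\theta-\eta.
\end{align*}
\end{theo}

\begin{coro}\label{co:histogram}
Let $c_1,\dots,c_k$ be nonnegative numbers with sum $1$ and let
$\eta>0$. There are a permutation $w$ and consecutive intervals of
integers $P_1,\dots,P_k$, all of the same size, such that the sums
$\sigma_s=\sum_{r\in P_s}f^w_r$ are not all zero and
\[
\Bigl|\frac{\sigma_s}{\sigma_1+\dots+\sigma_k}-c_s\Bigr|\le\eta
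\qquad\text{for }s=1,\dots,k.
\]
\end{coro}
\begin{proof}
Choose a small $\rho>0$, a much smaller $\eta'>0$, and then a large
integer $D$. Theorem~\ref{th:main}, with accuracy $\eta'$, gap $(k+s)D$
and $\theta=\rho c_s$, gives $w_s$ and $L_s$. Let $w$ be the direct sum
of $w_1,\dots,w_k$ and put $L=\sum L_s$. The interval $[\id,w]$ is the
product of the intervals $[\id,w_s]$. So, apart from an event of
probability $O(k\eta')$, the length of a uniform element is within
$D/4$ of $L+\sum_sx_s(k+s)D$, where the $x_s$ are independent Bernoulli
variables with means $\rho c_s$.

Let $P_s$ consist of the integers in
$[L+(k+s-\frac12)D,\ L+(k+s+\frac12)D)$. Outside the exceptional event,
the length lies in $P_s$ exactly when $x_s$ is the only variable equal
to $1$. Hence $P_s$ has probability $\rho c_s+O(\rho^2+k\eta')$.
\end{proof}

\begin{coro}\label{co:peaks}
Fix $k\ge2$ and $C>1$. For all sufficiently large $n$ there are
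$w\in\fs_n$ and degrees $r_1<r'_1<r_2<\dots<r'_{k-1}<r_k$ such that
\[
\min_sf^w_{r_s}>C\max_sf^w_{r'_s}.
\]
In particular $\poin_{[\id,w]}(q)$ is not unimodal.
\end{coro}
\begin{proof}
Apply Corollary~\ref{co:histogram} to $(\frac1k,0,\frac1k,\dots,0,\frac1k)$.
Pick a largest coefficient from each odd-numbered interval and a
smallest one from each even-numbered interval. Appending fixed points
to $w$ does not change the polynomial.
\end{proof}

\begin{remark}
The same holds in every Coxeter group with a standard parabolic
subgroup of type $A$ and large enough rank, for instance in $B_n$ and
$D_n$ for large $n$. A positive log-concave sequence is unimodal, so
Brenti's conjecture fails already for lower intervals in type $A$.
\end{remark}

\begin{remark}
The proof shows that $w$ exists but does not exhibit it, and the value
of $n$ is enormous.
\end{remark}

Here is the idea. The corner entry $N(0,0)$ of a table is an integer,
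so it changes in steps of one. We impose rank conditions that copy such
a change into $m$ different rows, with independent errors. Further
conditions add up the copies, which makes the error small compared with
the step. The sum is then doubled $K$ times and delivered to the
largest cell of the table. There one step changes the length by much
more than its standard deviation. Finally we adjust the largest cell so
that two consecutive values of $N(0,0)$ get the desired probabilities.

\section{A random table}\label{sec:random}
\subsection{Planting}
Suppose we are given positive row weights $y_i$, positive column
weights $y'_j$, and a set of \emph{marked} points $p$ with \emph{rates}
$\mu_p>0$. Put
\begin{equation}\label{eq:lambda}
\lambda(i,j)=y_iy'_j\exp\Bigl(-\sum\mu_{(i',j')}\Bigr),
\end{equation}
where the sum is over the marked points with $i'\ge i$ and $j'\ge j$.
A \emph{configuration} $(N,S)$ consists of independent random
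variables: a Poisson variable $N(z)$ with mean $\lambda(z)$ for each
cell, and a \emph{slack} $S_p\in\{0,1,2,\dots\}$ with
$\PP(S_p\ge s)=\exp(-\mu_ps)$ for each marked point. Its
\emph{observation} $\omega$ consists of the margins of $N$ and the
numbers $\omega_p=F_N(p)+S_p$.

\begin{lemma}\label{lm:plant}
Given $\omega$, the law of $N$ is proportional to $1/\prod_zN(z)!$ on
the tables that have the observed margins and satisfy
$F_N(p)\le\omega_p$ at all marked points.
\end{lemma}
\begin{proof}
By~\eqref{eq:lambda}, the product $\prod_z\lambda(z)^{N(z)}$ equals
$\exp(-\sum\mu_pF_N(p))$ times a function of the margins. Multiplied by
$\exp(-\sum\mu_pS_p)$, it becomes a function of $\omega$.
\end{proof}

This device is borrowed. Generating an instance together with a
solution is known as planting~\cite{AC}, and the use of tilted
independent variables to study lattice points is the basis of the
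maximum entropy method~\cite{BH}.

\subsection{Rows, columns and marked points}
We choose, in this order, a small $\eps>0$, a large even integer $m$,
and a large integer $K$. Each choice may depend on the earlier ones. We
put $E=\eps^{-7}$ and let $\gamma\in[1,3]$ be arbitrary. The constants
$c,C>0$ and those implied by $O(\cdot)$ are absolute. Constants with a
subscript $m$ may depend on $\eps$ and $m$. The symbol $o(1)$ refers to
$K\to\infty$ and is uniform in $\gamma$.

For $0\le t\le K$ let
\[
m_0=m,\qquad m_t=2\ \ (t\ge1),\qquad A_t=2^tm,\qquad a_t=A_t/m_t.
\]
Thus $a_0=1$ and $a_{t+1}=A_t$. Define $h_0=0$, $h_{t+1}=h_t+2m_t$,
$e_0=m+1$ and $e_{t+1}=e_t+m_t+1$, and put $I=h_{K+1}$ and $J=e_K+2$.

Rows $0$ and $I+1$ and columns $0$ and $J+1$ are \emph{outer}, and the
others are \emph{inner}. The rows and lines $i$ with $h_t<i\le h_{t+1}$
belong to \emph{stage} $t$. Line $0$ also belongs to stage $0$. An
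inner row is \emph{thin} if its index is even and \emph{wide} if it is
odd. Column $e_t$ is the \emph{wide} column of stage $t$, and columns
$e_t+1,\dots,e_t+m_t$ are its \emph{thin} columns. Columns $1,\dots,m$
are the \emph{stair} columns, and belong to stage $0$.

The points $(i,j)$ with $j\le m$ form the \emph{stair zone}, and those
with $e_t\le j\le e_t+m_t$ form \emph{zone} $t$. A line is
\emph{active} in zone $t$ if it belongs to stage $t$ or $t+1$. For such
a line put
\[
\tau_t(i)=\begin{cases}
e_t+m_t-\lfloor(i-h_t)/2\rfloor&\text{if $i$ is in stage $t$},\\
e_t&\text{if $i$ is in stage $t+1$ and is even},\\
e_t+m_t&\text{if $i$ is in stage $t+1$ and is odd}.
\end{cases}
\]
We mark the following points (see Figure~\ref{fig:marks}):
\begin{itemize}
\item $(0,k)$ and $(2k,0)$ for $1\le k\le m$;
\item $(2k-1,j)$ for $1\le k\le m$ and $m+1-k\le j\le m$;
\item $(i,\tau_t(i))$ whenever line $i$ is active in zone $t$.
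\end{itemize}
The rate is $m$ on the lines of stage $0$, and $A_t^{-1/2}$ on the
lines of stage $t\ge1$.

\begin{figure}[ht]
\[
\begin{array}{r|c|c|c|c}
\text{line}&\text{stair}&\text{zone 0}&\text{zone 1}&\text{zone 2}\\\hline
16&\oo\oo\oo\oo\oo&\oo\oo\oo\oo\oo&\xx\oo\oo&\xx\oo\oo\\
15&\oo\oo\oo\oo\oo&\oo\oo\oo\oo\oo&\oo\oo\xx&\oo\xx\oo\\
14&\oo\oo\oo\oo\oo&\oo\oo\oo\oo\oo&\xx\oo\oo&\oo\xx\oo\\
13&\oo\oo\oo\oo\oo&\oo\oo\oo\oo\oo&\oo\oo\xx&\oo\oo\xx\\\hline
12&\oo\oo\oo\oo\oo&\xx\oo\oo\oo\oo&\xx\oo\oo&\oo\oo\oo\\
11&\oo\oo\oo\oo\oo&\oo\oo\oo\oo\xx&\oo\xx\oo&\oo\oo\oo\\
10&\oo\oo\oo\oo\oo&\xx\oo\oo\oo\oo&\oo\xx\oo&\oo\oo\oo\\
9&\oo\oo\oo\oo\oo&\oo\oo\oo\oo\xx&\oo\oo\xx&\oo\oo\oo\\\hline
8&\xx\oo\oo\oo\oo&\xx\oo\oo\oo\oo&\oo\oo\oo&\oo\oo\oo\\
7&\oo\xx\xx\xx\xx&\oo\xx\oo\oo\oo&\oo\oo\oo&\oo\oo\oo\\
6&\xx\oo\oo\oo\oo&\oo\xx\oo\oo\oo&\oo\oo\oo&\oo\oo\oo\\
5&\oo\oo\xx\xx\xx&\oo\oo\xx\oo\oo&\oo\oo\oo&\oo\oo\oo\\
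4&\xx\oo\oo\oo\oo&\oo\oo\xx\oo\oo&\oo\oo\oo&\oo\oo\oo\\
3&\oo\oo\oo\xx\xx&\oo\oo\oo\xx\oo&\oo\oo\oo&\oo\oo\oo\\
2&\xx\oo\oo\oo\oo&\oo\oo\oo\xx\oo&\oo\oo\oo&\oo\oo\oo\\
1&\oo\oo\oo\oo\xx&\oo\oo\oo\oo\xx&\oo\oo\oo&\oo\oo\oo\\
0&\oo\xx\xx\xx\xx&\oo\oo\oo\oo\xx&\oo\oo\oo&\oo\oo\oo
\end{array}
\]
\caption{The marked points (black) for $m=4$ and $K=2$. A wide column
separates each zone from the next.}
\label{fig:marks}
\end{figure}

If $i$ is a thin row whose lines are active in zone $t$, we say that it
is \emph{tied} to the columns $j$ with $\tau_t(i)<j\le\tau_t(i-1)$.
These ties match the thin rows of stage $t$ bijectively with the thin
columns of stage $t$. They also tie each thin row of stage $t+1$ to the
set of all thin columns of stage $t$.

\subsection{Weights}
Put
\begin{gather*}
M_t=(3/4)^{K-t}A_K/\sqrt E,\qquad H=M_K/\eps,\qquad H'=\gamma M_K/\eps^3,\\
R_0=\sqrt m,\qquad R_t=A_t^{3/2}+(\eps/E)(4/5)^{K-t}A_t^2\quad(t\ge1).
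\end{gather*}
The weights are as follows.
\begin{center}
\begin{tabular}{l|l}
row or column&weight\\\hline
row $0$, column $0$&$H$\\
row $I+1$, column $J+1$&$H'$\\
stair column&$1$\\
wide column of stage $t\ge0$, wide row of stage $t\ge1$&$M_t$\\
thin column of stage $t\ge0$, thin row of stage $t\ge1$&$R_t/M_t$
\end{tabular}
\end{center}
The weights of the rows of stage $0$ are determined by requiring
\[
\lambda(z_k)=\lambda(z'_k)=R_0,\qquad\text{where }
z_k=(2k-1,m+1-k),\quad z'_k=(2k,e_0),
\]
for $1\le k\le m$.

Call a cell \emph{large} if its mean is at least $(5/4)^K$. A
\emph{crossing of stage $t$} is a cell where a thin row or column of
stage $t$ meets an outer column or row, or meets a wide column or row
of a stage $s$ with $|s-t|\le2$. Cells in wide rows of stage $0$ are
not counted as crossings.

\begin{lemma}\label{lm:sizes}
\leavevmode
\begin{enumerate}
\item[(a)] Always $c_my_iy'_j\le\lambda(i,j)\le y_iy'_j$. If $i>2m$ or
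$j>2m+1$, then $\lambda(i,j)\ge cy_iy'_j$.
\item[(b)] The inner rows of stages at most $t$ have total weight
$O(M_t)$, and so do the inner columns of these stages.
\item[(c)] A cell is large if it lies in an outer row or column, or in
a wide row and a wide column, or in a wide row of stage at least $1$
and a stair column.
\item[(d)] A crossing of stage $t$ has mean at least $cR_t$.
\end{enumerate}
\end{lemma}
\begin{proof}
The rates on the lines above line $2m$ sum to
$8\sum_{t\ge1}A_t^{-1/2}\le1$. The remaining marked points have
$i\le2m$ and $j\le2m+1$, and their rates have sum $O_m(1)$. This gives
(a). It also shows that the wide rows of stage $0$ have weight between
$R_0$ and $O_m(1)$, and that the thin ones have weight between
$R_0/M_0$ and $O_m(1/M_0)$.

We have $M_0=c_m(3/2)^K$ and $M_t^2=(9/4)^{K-t}A_t^2/E\ge R_t$. So
$R_t/M_t\le M_t$, and (b) follows by summing a geometric series. For
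(c), note that $M_0\ge c_m(3/2)^K$ and that
$HR_t/M_t\ge2^t(4/3)^{K-t}\ge(4/3)^K$. For (d), the crossings $z'_k$
have mean $R_0$, the outer crossings of stage $0$ are large, and all
other crossings have $i>2m$ or $j>2m+1$, so (a) applies.
\end{proof}

\section{Amplifying the move of one rook}\label{sec:amplify}
Put $d_0=m^{7/8}$ and $d_t=A_t^{7/8}+\eps^{1/4}(9/10)^{K-t}A_t$ for
$t\ge1$. Then
\begin{equation}\label{eq:dsum}
\sum_{t=0}^Kd_t/A_t=O(\eps^{1/4}).
\end{equation}
A configuration is \emph{good} if it has the following six properties,
where $h_{K+2}$ means $I$.
\begin{enumerate}
\item[(G1)] The slacks are zero on the lines of stage $0$, and at most
$d_t$ on the lines of stage $t\ge1$.
\item[(G2)] In the rows of stage $0$, the table vanishes in the thin
columns of stage $0$, in the cells $(2k,j)$ with $1\le j\le m$, and in
the cells $(2k-1,j)$ with $1\le j\le m-k$.
\item[(G3)] Each of the $2m$ entries $N(z_k)$, $N(z'_k)$ is within
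$m^{3/10}$ of its mean, and their sum is within $d_0$ of its mean. For
each thin column $j$ of stage $0$ the rectangle $[1,h_2]\times\{j\}$ is
$m^{3/10}$-regular, and the union of these rectangles is $d_0$-regular.
\item[(G4)] For each thin row $i$ and thin column $j$ of stage $t\ge1$,
the rectangles $\{i\}\times[1,e_t+2]$ and $[1,h_{t+2}]\times\{j\}$ are
$d_t$-regular.
\item[(G5)] The rectangle $[0,I]\times[0,J]$ is
$H\sqrt{E/\eps}$-regular.
\item[(G6)] We have $N(z)\ge\lambda(z)/2$ at all crossings, and
$|N(z)-\lambda(z)|\le\lambda(z)^{3/5}$ at all large cells.
\end{enumerate}

\begin{lemma}\label{lm:good}
A configuration fails to be good with probability at most
$\exp(-cE/\sqrt\eps)$.
\end{lemma}
\begin{proof}
Call a probability negligible if it can be made arbitrarily small by
taking first $m$ and then $K$ large. We use Lemmas~\ref{lm:poisson}
and~\ref{lm:sizes} throughout.

Property (G1) fails with probability at most
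$O(m^2)\exp(-m)+8\sum_t\exp(-A_t^{3/8})$, which is negligible.

In (G2), a cell in a thin row or column has mean $O_m(1/M_0)$. A cell
$(2k-1,j)$ with $1\le j\le m-k$ has the same weights as $z_k$, but the
sum in~\eqref{eq:lambda} contains at least one more rate $m$, that of
the point $(2m-1,j)$. Its mean is therefore at most $\sqrt m\exp(-m)$.
So the failure of (G2) is negligible.

The sets in (G3) have mean $O(m^{1/2})$ or $O(m^{3/2})$, and the
permitted deviations are $m^{3/10}$ and $m^{7/8}$ respectively. The
failure probability is $O(m)\exp(-cm^{1/10})$.

The eight or fewer rectangles of stage $t$ in (G4) have mean $O(R_t)$,
and
\[
\min\Bigl\{\frac{d_t^2}{R_t},\,d_t\Bigr\}\ge
\min\Bigl\{A_t^{1/4},\ \frac E{\sqrt\eps}\Bigl(\frac{81}{80}\Bigr)^{K-t}\Bigr\}.
\]
Summing over $t$ gives $C\exp(-cE/\sqrt\eps)$ plus a negligible term.

The rectangle in (G5) has mean $O(H^2)$, so (G5) fails with probability
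at most $8\exp(-cE/\eps)$.

Finally, there are $O(m)$ crossings of stage $0$, there are $O(1)$
crossings of each later stage, and there are $O_m(K^2)$ large cells.
Hence the failure of (G6) is negligible.
\end{proof}

The next proposition is the heart of the construction. Once the
observation is known, $F_N(I,J)$ can only move in steps of about $A_K$.

\begin{prop}\label{pr:rigid}
Let $(N,S)$ and $(N^*,S^*)$ be good configurations with the same
observation. Put $\Delta=F_N-F_{N^*}$, and let $x$ be the integer
$-\Delta(0,0)$.
\begin{enumerate}
\item[(a)] If $i\le2m$ and $j\le m$, then
$|\Delta(i,j)|\le|x|+2m^{3/10}$.
\item[(b)] If line $i$ is active in zone $t$ and $j$ is a thin column
of stage $t$, then
\[
|\Delta(i,j)-\Delta(i,j-1)-a_tx|\le
\begin{cases}6m^{3/10}&\text{if }t=0,\\ C\eps^{1/4}a_t&\text{if }t\ge1.\end{cases}
\]
\item[(c)] $\Delta(I,J)=A_K\bigl(x+O(\eps^{1/4})\bigr)$.
\end{enumerate}
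\end{prop}
\begin{proof}
Let $X=N-N^*$. At a marked point $\Delta(p)=S^*_p-S_p$. This is zero in
stage $0$ and has absolute value at most $d_t$ in stage $t\ge1$. Each
$d$-regularity condition bounds $|X|$ by $2d$ on the rectangles
concerned.

We start in the stair zone. By (G2), the only cell of
$[1,2k-1]\times[1,m+1-k]$ where $X$ can be nonzero is $z_k$. The two
eastern corners of this rectangle are marked, so
$X(z_k)=-\Delta(2k-1,0)-x$. Since $(2k,0)$ is marked too,
\begin{equation}\label{eq:copy}
X(2k,0)=-\Delta(2k-1,0)=x+X(z_k).
\end{equation}
For $1\le j\le m-k$ the empty rectangle $[1,2k-1]\times[1,j]$ gives
$\Delta(2k-1,j)=-X(z_k)$. For all $j\le m$ we have
$\Delta(2k,j)=\Delta(2k-1,j)+X(2k,0)$. This proves (a).

Next suppose that the thin row $i$ is tied to the columns
$j_1+1,\dots,j_2$. The points $(i,j_1)$ and $(i-1,j_2)$ are marked, and
by the definition of $F$,
\begin{equation}\label{eq:tie}
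\begin{split}
X(i,0)-\sum_{j=j_1+1}^{j_2}X(0,j)={}&\Delta(i,j_1)-\Delta(i-1,j_2)
-X(\{i\}\times[1,j_1])\\
&+X([1,i-1]\times[j_1+1,j_2]).
\end{split}
\end{equation}
Let $B_t$ be the sum of $X(0,j)$ over the thin columns of stage $t$.

For $i=2k$ in stage $0$, the right side of~\eqref{eq:tie} is
$-X(z'_k)$ by (G1) and (G2). Together with~\eqref{eq:copy} this shows
that the column $j$ tied to row $2k$ has
\begin{equation}\label{eq:first}
X(0,j)=x+X(z_k)+X(z'_k).
\end{equation}
Summing over $k$ and using (G3) we get $|B_0-A_0x|\le2d_0$.

Now let $i$ be a thin row of stage $t\ge1$, and let $j$ be the column
of stage $t$ tied to it. Applying~\eqref{eq:tie} to the two ties of
row $i$ gives
\[
|X(i,0)-B_{t-1}|\le4d_t+4d_{t-1},\qquad|X(i,0)-X(0,j)|\le6d_t.
\]
Since $a_t=A_{t-1}$, both $X(0,j)/a_t$ and $B_t/A_t$ differ from
$B_{t-1}/A_{t-1}$ by $O(d_t/A_t+d_{t-1}/A_{t-1})$. By induction
and~\eqref{eq:dsum},
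\begin{equation}\label{eq:later}
X(0,j)=a_t\bigl(x+O(\eps^{1/4})\bigr).
\end{equation}

We have $\Delta(i,j)-\Delta(i,j-1)=X(0,j)+X([1,i]\times\{j\})$, so (b)
follows from \eqref{eq:first}, \eqref{eq:later}, (G3) and (G4). Part
(c) follows from (b), because $(I,e_K)$ is marked and $J=e_K+2$.
\end{proof}

We also need to know that a step from $x$ to $x+1$ is not too
expensive. Let $U(i)=a_t$ if $i$ is a thin row of stage $t$, and
$U(i)=0$ otherwise. Let $V(0)=-1$, let $V(j)=0$ for $1\le j\le m$, and
let $V(j)=a_t(j-e_t)$ in zone $t$. Define
\[
\Phi(i,j)=\begin{cases}
a_t(j-\tau_t(i))&\text{if $(i,j)$ is in zone $t$ and line $i$ is active there},\\
U(i)+V(j)&\text{otherwise},
\end{cases}
\]
and put $\delta=\partial\Phi$. The function $\Phi$ vanishes at all
marked points, so adding $\delta$ to $N$ does not change the
observation. Also $\Phi(0,0)=-1$ and $|\Phi|\le2A_K$.

\begin{lemma}\label{lm:shift}
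The matrix $\delta$ is supported on large cells, and
\[
\sum_z\delta(z)^2/\lambda(z)=O(E).
\]
\end{lemma}
\begin{proof}
Across a thin row of stage $t$, the function $\Phi$ increases by $a_t$
everywhere. Indeed, the increase is $a_t\cdot1$ in zone $t$, it is
$a_{t-1}m_{t-1}=a_t$ in zone $t-1$, and it is $U(i)-U(i-1)=a_t$
elsewhere. Likewise the increase of $\Phi$ across a thin column or a
stair column is the same on every line. Hence an inner cell with
$\delta\ne0$ lies in a wide row and a wide column. The first claim now
follows from Lemma~\ref{lm:sizes}(c).

The function $\Phi-U-V$ is $O(A_t)$ on the active lines of zone $t$ and
zero elsewhere. So an inner cell with $\delta\ne0$ has row and column
stages differing by at most $2$, and there $\delta=O(A_t)$, where $t$
is either stage. Where an inner row or column of stage $t$ meets an
outer one, $\delta=O(A_t)$. In the corner cells $\delta=O(A_K)$, and
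$\delta(0,0)=-1$.

The cell $(0,0)$ and the cells in rows or columns of stage $0$
contribute $O_m(1)$ nonzero terms, each of size $O_m((4/5)^K)$. By
Lemma~\ref{lm:sizes}(a) the remaining cells contribute at most a
constant times
\[
\frac{A_K^2}{H^2}+\sum_{t=1}^K\Bigl(\frac{A_t^2}{M_t^2}+\frac{A_t^2M_t}{R_tH}\Bigr)
\le\eps^2E+E\sum_{t=1}^K\Bigl(\Bigl(\frac49\Bigr)^{K-t}+\Bigl(\frac{15}{16}\Bigr)^{K-t}\Bigr),
\]
which is $O(E)$.
\end{proof}

Call a good configuration \emph{typical} if in addition
\[
\Bigl|\sum_z\delta(z)\frac{N(z)-\lambda(z)}{\lambda(z)}\Bigr|\le E
\qquad\text{and}\qquad|F_N(I,J)-\EE F_N(I,J)|\le A_K/8.
\]
The two variables have variances $O(E)$ and $O(H^2)$, and
$H^2=\eps^5A_K^2$. By Chebyshev's inequality and Lemma~\ref{lm:good}, a
configuration is typical with probability $1-O(\eps^5)$.

\begin{lemma}\label{lm:ratio}
If $(N,S)$ is typical, then $N+\delta$ is a table, and
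$(N+\delta,S)$ is at least $\exp(-CE)$ times as likely as $(N,S)$.
\end{lemma}
\begin{proof}
In a cell with $\delta\ne0$ we have $|\delta|=O(\sqrt{E\lambda})$ and
$|N-\lambda|\le\lambda^{3/5}$. So every integer $k$ between $N$ and
$N+\delta$ satisfies $|k-\lambda|\le2\lambda^{3/5}$, and in particular
is positive. The cell contributes the factor
$\lambda^\delta N!/(N+\delta)!$ to the ratio of probabilities. This is
a product of $|\delta|$ terms $(\lambda/k)^{\sgn\delta}$, so its
logarithm is
\[
-\delta\frac{N-\lambda}\lambda+O\Bigl(\frac{\delta^2}\lambda+\frac{|\delta|}{\lambda^{4/5}}\Bigr).
\]
Sum over the cells. The main terms total at most $E$ in absolute value,
the first error terms total $O(E)$, and the second ones total $o(1)$
because the cells are large.
\end{proof}

\section{The top permutation}\label{sec:top}
By Markov's inequality we can fix an observation $\omega$ such that the
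conditional law $\nu=\PP(\,\cdot\mid\omega)$ satisfies
\begin{equation}\label{eq:omega}
\nu(\text{not good})\le\exp(-cE/\sqrt\eps),\qquad\nu(\text{not typical})\le\eps.
\end{equation}
From now on all configurations have the observation $\omega$. The
slacks are then determined by the table, so we may speak of good and
typical tables. Fix a typical table $N^*$ with slacks $S^*$, and define
$\Delta$ and $x$ relative to it as in Proposition~\ref{pr:rigid}. A
typical table has $|\Delta(I,J)|\le A_K/4$, and therefore $x=0$.

The conditions $F_N(p)\le\omega_p$ define an intersection of lower
intervals, which need not have a top element. We now find a single
table $W$ that satisfies them and lies above all the tables we care
about.

Put $b_0=\lceil m^{1/3}\rceil$, put $b_t=3a_t/2$ for $t\ge1$, and let
$G=K2^K$. Define an integer function $g$ on the points as follows.
\begin{itemize}
\item For $i\le2m$ and $j\le m$, let $g(i,j)=0$ if $(i,j)$ is marked.
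At the unmarked points let $g(i,j)=2b_0$ if $i$ is odd and $j\ge1$, and
$g(i,j)=b_0$ otherwise.
\item On a line $i$ active in zone $t$, let
$g(i,j)=S^*_{(i,\tau_t(i))}+b_t|j-\tau_t(i)|$ throughout that zone.
\item At all other points let $g=G$.
\end{itemize}
Then $0\le g\le G$, and $g(p)=S^*_p$ at every marked point.

\begin{prop}\label{pr:top}
The matrix $W=N^*+\partial g$ is a table. It has the observed margins,
and $F_W(p)=\omega_p$ at all marked points. Every typical table $N$
satisfies $N\preceq W$ and $N+\delta\preceq W$.
\end{prop}
\begin{proof}
The statements about margins and marked points hold by construction. To
prove $W\ge0$ we go through all cells. Recall that $N^*\ge\lambda/2$ at
the crossings, at the large cells and at the cells $z_k$. Also
$m^{1/3}$ is much smaller than $R_0$, and $A_t^{4/3}$ is much smaller
than $R_t$ for $t\ge1$.

\emph{1. A thin row $i$ of stage $t$.} Here $\partial g$ is the
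increment in $j$ of the jump $g(i,j)-g(i-1,j)$. The jump is weakly
increasing within each zone:
\begin{itemize}
\item In a zone $s$ where line $i$ is active, it is a constant plus
$b_s(|j-j_1|-|j-j_2|)$ with $j_1<j_2$.
\item In the stair zone, if $i=2k\le2m$, it is $-b_0$ for $j\le m-k$
and $b_0$ for larger $j$.
\item In all other cases it is zero.
\end{itemize}
So $\partial g<0$ can only happen in a wide or outer column next to one
of the zones in the first two cases, that is, at a crossing of stage
$t$. There $|\partial g|=O(m^{1/3})$ if $t=0$, and
$|\partial g|=O(A_t^{4/3})$ if $t\ge1$. By Lemma~\ref{lm:sizes}(d) this
is less than $\lambda/2$.

\emph{2. A thin column $j$ of stage $t$ and a row that is not thin.}
The jump $g(i,j)-g(i,j-1)$ is $\pm b_t$ on the lines active in zone $t$
and zero on the others. It is the same on both lines bounding a wide
row of stage $0$, since $\tau_0(2k-1)=\tau_0(2k-2)$. Hence
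$\partial g\ne0$ only at crossings of stage $t$, where
$|\partial g|\le2b_t<\lambda/2$.

\emph{3. A stair column and a row that is not thin.} Across the row
$2k-1\le2m$, the jump of $g$ is weakly increasing for $0\le j\le m$
except for one drop of $2b_0$ at $j=m+1-k$. So in this row
$\partial g<0$ only at $z_k$, where $2b_0<R_0/2$. In the other rows
$\partial g=O(b_0)$ and the cells are large.

\emph{4. A wide row of stage $0$ and a wide or outer column.} The jump
of $g$ across the row is $O(b_0)$ everywhere, and the cell is large.

\emph{5. The remaining cells.} Both weights are at least $M_0$, so
$\lambda\ge c_m(9/4)^K$, while $|\partial g|\le4K2^K$.

Thus $W$ is a table. For the last statement let $N$ be typical, so that
$x=0$. We must show that $\Delta\le g$ and $\Delta+\Phi\le g$.

At a marked point $\Delta=S^*_p-S_p\le g$ and $\Phi=0$. At an unmarked
point with $i\le2m$ and $j\le m$, Proposition~\ref{pr:rigid}(a) gives
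$|\Delta|+|\Phi|\le2m^{3/10}+1\le b_0$. On an active line in zone $t$,
each step away from the marked point increases $g$ by $b_t$. By
Proposition~\ref{pr:rigid}(b), the step changes $\Delta$ and
$\Delta+\Phi$ by at most $b_t$. At all other points (G5) gives
$|\Delta|+|\Phi|\le2H\sqrt{E/\eps}+2A_K=O_m(2^K)$, which is less than
$G$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}
\begin{proof}[\bf Proof of Theorem~\ref{th:main}]
Let $\Omega$ be the set of tables $N\preceq W$. By
Lemma~\ref{lm:plant} and Proposition~\ref{pr:top}, $\nu(N)$ is
proportional to $1/\prod_zN(z)!$ on $\Omega$.

\medskip\noindent\emph{The two phases.}
Put $\xi(N)=\Delta(I,J)/A_K$. On $\Omega$ we have
\[
\xi\le g(I,J)/A_K\le3/2+d_K/A_K\le7/4.
\]
A good table has $\xi=x+O(\eps^{1/4})$ by
Proposition~\ref{pr:rigid}(c), so a good table in $\Omega$ has $x\le1$.
Split $\Omega$ into the sets $\Omega_0$, $\Omega_1$ and $\Omega_-$ of
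good tables with $x=0$, $x=1$ and $x<0$, and the set
$\Omega_{\rm bad}$ of the remaining tables.

All typical tables lie in $\Omega_0$. Their translates by $\delta$ lie
in $\Omega_1\cup\Omega_{\rm bad}$, and by Lemma~\ref{lm:ratio} they
have total measure at least $(1-\eps)\exp(-CE)$. In view
of~\eqref{eq:omega}, there is an absolute constant $C_0$ such that
\begin{equation}\label{eq:phases}
\begin{gathered}
\nu(\Omega_0)\ge1-\eps,\qquad\exp(-C_0E)\le\nu(\Omega_1)\le\eps,\\
\nu(\Omega_-)\le\eps,\qquad\nu(\Omega_{\rm bad})\le\exp(-cE/\sqrt\eps).
\end{gathered}
\end{equation}

\medskip\noindent\emph{Balancing the phases.}
Let $Y=Y(N)$ be the entry in the top right cell $(I+1,J+1)$, and let
$Y^*=Y(N^*)$. Then $Y^*=(1+o(1))H'^2$ and $Y=Y^*+\Delta(I,J)$. On
$\Omega$ we have $-F_{N^*}(I,J)\le\Delta(I,J)\le2A_K$, and
$F_{N^*}(I,J)=O(H^2)$. Hence
\begin{equation}\label{eq:Y}
Y=\bigl(1+O(\eps^4)\bigr)H'^2\qquad\text{on }\Omega.
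\end{equation}
Put $s_1=\lceil(2C_0+1)EY^*/A_K\rceil=o(H'^2)$. For $0\le s\le s_1$,
let $N^{(s)}$ be $N$ with its top right entry decreased by $s$. This
does not affect $F_N$ at any point. By~\eqref{eq:Y}, the map
$N\mapsto N^{(s)}$ is a bijection from $\Omega$ to the set of tables
$\preceq W^{(s)}$.

Let $w_s$ be the permutation that Lemma~\ref{lm:bruhat} assigns to
$W^{(s)}$. Through the bijection, the table of a uniform element of
$[\id,w_s]$ has a law $\pi_s$ on $\Omega$, with
\[
\pi_s(N)\propto\nu(N)T_s(N),\qquad
T_s(N)=\prod_{k=0}^{s-1}\frac{Y-k}{Y^*-k}.
\]
The factor $T_s$ is weakly increasing in $\xi$. With $\kappa_s=sA_K/Y^*$
we have $\log T_s=\kappa_s\xi+o(1)$, uniformly for $|\xi|\le2$. Note
that $0\le\kappa_s\le(2C_0+1)E+o(1)$.

On $\Omega_0$ and $\Omega_1$, the value of $\xi$ is within $1/4$ of $0$
and $1$ respectively. So~\eqref{eq:phases} gives, for every $s$,
\[
\pi_s(\Omega_-)\le\frac\eps{1-\eps},\qquad
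\pi_s(\Omega_{\rm bad})\le2\exp\bigl(3\kappa_s-cE/\sqrt\eps\bigr)\le\eps.
\]
The last inequality holds because $c$ and $C_0$ do not depend on
$\eps$. At the two ends of the range,
\[
\pi_0(\Omega_1)\le2\eps,\qquad
\frac{\pi_{s_1}(\Omega_0)}{\pi_{s_1}(\Omega_1)}
\le\exp\bigl(C_0E-\kappa_{s_1}/2+o(1)\bigr)\le\eps.
\]
Passing from $s$ to $s+1$ multiplies the weights by a constant times
$Y-s$. By~\eqref{eq:Y}, this changes every probability by $O(\eps^4)$.
Therefore, for any $\theta\in[0,1]$, some $s$ satisfies
\begin{equation}\label{eq:balance}
\pi_s(\Omega_0)=1-\theta+O(\eps),\qquad\pi_s(\Omega_1)=\theta+O(\eps).
\end{equation}

\medskip\noindent\emph{The lengths.}
Fix this $s$ and put
\[
w=w_s,\qquad L=\Lambda\bigl((N^*)^{(s)}\bigr),\qquad
D=\tfrac12A_KH'^2=\tfrac12\gamma^2\eps m^38^K.
\]
Let $N\in\Omega_0\cup\Omega_1$, and apply Lemma~\ref{lm:length} to
$N^{(s)}$ and $(N^*)^{(s)}$. The top right cell touches only the point
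$(I,J)$, and it contributes
\[
\tfrac14\Delta(I,J)(Y+Y^*-2s)=D\bigl(x+O(\eps^{1/4})\bigr).
\]
By (G5) and (G6), the other entries of $N+N^*$ sum to $O(HH')$, and
$|\Delta|\le2H\sqrt{E/\eps}$ at all points. Each cell touches at most
four points, so the other cells contribute
$O(H^2H'\sqrt{E/\eps})=O(\sqrt\eps\,D)$. Thus
\[
\Lambda(N^{(s)})=L+xD+O(\eps^{1/4}D).
\]

The number of rooks is $n=O(H'^2)$. By Lemma~\ref{lm:length}, the
standard deviation of $\ell(u)$ given its table is
\[
O(H'^3)=O\bigl(D/(\eps^3\sqrt E)\bigr)=O(\sqrt\eps\,D).
\]
So, given a table in $\Omega_x$ with $x\in\{0,1\}$, Chebyshev's
inequality shows that $|\ell(u)-L-xD|\le C\eps^{1/4}D$ with probability
$1-O(\sqrt\eps)$. Combined with~\eqref{eq:balance}, this gives both
inequalities of the theorem if $\eps$ is small enough in terms of
$\eta$.

Finally, keep $\eps$ and $m$ fixed. As $K$ runs through all large
integers and $\gamma$ through $[1,3]$, the number $D$ takes every
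sufficiently large real value.
\end{proof}

\section{Open problems}\label{sec:open}
Our examples are designed for the proof, and they leave room for
positive results about smaller or more natural permutations.
\begin{itemize}
\item
What is the least $n$ for which some lower interval in $\fs_n$ is not
unimodal? Can a counterexample be written down explicitly?
\item
Is $\poin_{[\id,w]}(q)$ unimodal when $w$ avoids the patterns 4231,
35142, 42513 and 351624? These intervals are the sets of rook
configurations on skew Ferrers boards studied in~\cite{Sj}, and our
construction does not decide the question for them.
\item
Corollary~\ref{co:histogram} realises every shape in a window of
degrees, but the window may hold only a small part of the interval. Is
every probability measure on the real line a limit of rescaled rank
distributions of whole lower intervals?
\item
Does the proportion of $w\in\fs_n$ with a unimodal Poincar\'e
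polynomial tend to $1$?
\end{itemize}

\end{document}
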